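\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\crs}{cr}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\title{A transchromatic formula for unstable periodic homotopy\\
and the failure of completions above height one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We relate the Bousfield--Kuhn functors of different heights by a single
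formula. For $t\leq n$ and any exact functor $\Lambda$ from $T(n)$--local to
$T(t)$--local spectra, we construct a spectrum $Q$ and a natural map
$Q\otimes\Phi_tX\to\Lambda\Phi_nX$. This map is an equivalence for all
spherically resolved spaces, and it induces an equivalence of Goodwillie towers
on all finite complexes. We compute the Euler characteristic of $Q$ in the case
of Morava $E$--theory. We deduce that, for large classes of finite complexes,
the $v_n$--periodic homotopy has the full Bousfield class of the telescope
$T(n)$ at every height. These classes include all nontrivial $2$--connected
complexes with torsion-free homology and, at almost every prime, each
rationally nontrivial simply connected complex. For $n\geq2$, neither the
$E(n)$--localization nor the Bendersky--Thompson $E(n)$--completion preserves
the $v_n$--periodic homotopy groups of any of these complexes.
\end{abstract}

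\section{Introduction}

Bendersky and Thompson \cite{BT} attached a completion $X\to\hat X_E$ and a
homotopy spectral sequence to a space $X$ and a suitable ring spectrum $E$.
Bousfield \cite{B03} placed these constructions in a general theory of
cosimplicial resolutions, valid for every ring spectrum. When $E$ is periodic,
their main purpose is to compute the $v_n$--periodic homotopy groups of $X$,
and for this the completion must preserve those groups. At height one the
program succeeds. The $K$--localization preserves the $v_1$--periodic homotopy
of spheres and $H$--spaces \cite{MT,B99}, and the $K$--completion has been
used to compute that of spheres and Lie groups \cite{BT,BD}. It is natural to
ask for which finite complexes the same is true at a height $n\geq2$.

We show that the answer is negative, at every height $n\geq2$, for the standard
examples and for many more. If $X$ is a nontrivial $2$--connected finite
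complex with torsion-free homology at $p$, then \emph{no} map from $X$ to an
$E(n)_*$--local space is a $v_n$--periodic equivalence. The same holds for
iterated sphere bundles, for simply connected compact Lie groups at odd primes,
and for each rationally nontrivial simply connected finite complex at almost
all primes (see Theorems \ref{thm:examples} and \ref{thm:failure}). We obtain
this from a positive statement. For these spaces and every $n\geq1$, the
Bousfield--Kuhn spectrum $\Phi_nX$ has a nonzero $T(n)$--local smash product
with each nonzero $T(n)$--local spectrum (see Theorem \ref{thm:full}).

The failure ultimately comes from the disproof of the telescope conjecture by
Burklund--Hahn--Levy--Schlank \cite{BHLS}. By stabilization, their theorem
shows at once that $\Phi_nS^m$ is not $K(n)$--local for some $m$ depending on
$n$. The difficulty is to treat one fixed complex at all heights. In general
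$\Phi_nX$ is not dualizable, and it is not the limit of its Goodwillie tower
\cite{BH}.

Our main tool carries information upward from one height to another. Let
$1\leq t\leq n$, and let $\Lambda$ be an \emph{arbitrary} exact functor from
$T(n)$--local to $T(t)$--local spectra. We construct a spectrum $Q_\Lambda$,
independent of $X$, and a natural map
$$Q_\Lambda\otimes\Phi_tX\longrightarrow\Lambda\Phi_nX .$$
It is an equivalence for spheres, classical groups and all other spherically
resolved spaces, and it induces an equivalence of Goodwillie towers on all
finite complexes (see Theorems \ref{thm:products} and \ref{thm:formula}). For
instance, the $T(t)$--localization of the $v_n$--periodic homotopy of a sphere
is a fixed multiple of its $v_t$--periodic homotopy. When $\Lambda$ is Morava
$E$--homology evaluated at the generic point of height $t$, we show that
$Q_\Lambda$ has Euler characteristic
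$$(1-p^t)(1-p^{t+1})\cdots(1-p^{n-1})$$
and is therefore nonzero (see Theorem \ref{thm:euler}). The applications then
follow by adapting $\Lambda$ to a given Bousfield class, with the help of the
chromatic Nullstellensatz of Burklund--Schlank--Yuan \cite{BSY}.

Several ideas come from earlier work. Our natural map is built from Kuhn's maps
$\Phi_tX\to L_{T(t)}\Sigma^m\Sigma^\infty\Omega^mX$ \cite{K08}. Heuts
\cite{Heu} studied the Goodwillie tower of $\Phi_t$, and Shi \cite{Shi} gave a
universal property of $\Phi_t$ at a single height. The use of the
Arone--Mahowald theorem \cite{AM} to split a comparison map on spheres goes
back to Behrens--Rezk \cite{BR}. The closest earlier calculation is Zhu's
determination of the Morava $E$--homology of $\Phi_2S^{2m+1}$ \cite{Zhu}, in
which our factor $p-1$ for $(n,t)=(2,1)$ can be seen. Our Euler characteristic
is computed with the characters of Hopkins--Kuhn--Ravenel \cite{HKR}, separated
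into connected and \'etale parts as in Stapleton \cite{Sta}.

We do not treat every finite complex with nonzero $K(n)$--homology, since we
need the detection hypothesis of Definition \ref{defn:visible}. Nor do we
decide whether $T(n)$--equivalences of spaces are $T(n-1)$--equivalences
\cite[Question 2]{BHS}.

The remaining sections are:
\begin{enumerate}
\item[2.] Telescopic functors and their Goodwillie towers
\item[3.] Product-preserving functors have the tower of $\Phi_t$
\item[4.] The transchromatic formula
\item[5.] The coefficient spectrum for Morava $E$--theory
\item[6.] Bousfield classes of periodic homotopy
\item[7.] Examples of full spaces
\item[8.] Completions above height one
\end{enumerate}

\section{Telescopic functors and their Goodwillie towers}

We fix notation and state the known results on which we rely.

\subsection{Conventions}\label{sec:conv}
We work at a fixed prime $p$ and use $\infty$--categories. Spaces and mapping
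spaces are pointed, $\Scal_*$ is the category of spaces, and homology is
reduced. For $n\geq1$, let $\Sp_{T(n)}$ be the category of $T(n)$--local
spectra, with product $M\otimes_nN=L_{T(n)}(M\wedge N)$. We write $\hom(M,N)$
for a function spectrum and $M^\vee$ for a dual. If $V$ is a finite complex of
type $n$, then $\pi_*(V\wedge-)$ detects equivalences in $\Sp_{T(n)}$ and
preserves filtered colimits of that category. Localization at $T(n)$ does not
change $K(n)$--homology, so $K(n)_*$ has a K\"unneth isomorphism for
$\otimes_n$.

\subsection{The Bousfield--Kuhn functors}\label{sec:BK}
By \cite{B01} and \cite{K08}, there is a functor
$\Phi_n\colon\Scal_*\to\Sp_{T(n)}$ with these properties:
\begin{enumerate}
\item[(i)] Let $v\colon\Sigma^dV\to V$ be an unstable $v_n$--self map of a
finite complex of type $n$. Then $\hom(V,\Phi_nX)$ is the periodic spectrum
$\Phi_vX$ determined by $v^*\colon\Map(V,X)\to\Omega^d\Map(V,X)$. Its homotopy
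groups are $v^{-1}\pi_*(X;V)$.
\item[(ii)] $\Phi_n$ preserves finite limits and sequential colimits, and it
vanishes on spaces with only finitely many nonzero homotopy groups.
\item[(iii)] There is a natural equivalence
$\Phi_n\Omega^\infty M\simeq L_{T(n)}M$.
\end{enumerate}
A map $f$ is a \emph{$v_n$--periodic equivalence} when $\Phi_nf$ is an
equivalence. The unit $X\to\Omega^\infty\Sigma^\infty X$ gives the
\emph{stabilization map} $h\colon\Phi_nX\to L_{T(n)}\Sigma^\infty X$.

\subsection{Goodwillie towers}\label{sec:towers}
Let $F\colon\Scal_*\to\Sp_{T(t)}$ be \emph{reduced}, meaning that $F(*)=0$. We
do not assume that $F$ preserves filtered colimits. By \cite{Goo} and
\cite[6.1]{Lur}, there is a universal map $\eta\colon F\to P_kF$ to a
$k$--excisive functor. It is constructed by finite limits and sequential
colimits from the values of $F$ on joins with finite sets. Thus $P_k$ is exact,
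commutes with $Q\otimes_t-$, and commutes with restriction to finite complexes.
We put
$$Q_mF=\Sigma^{-m}F(S^m),\qquad \partial F=\colim_mQ_mF\in\Sp_{T(t)},$$
using the canonical maps $\Sigma F(S^m)\to F(S^{m+1})$. Then
$P_1F(S^0)=\partial F$, and $\partial\eta$ is an equivalence.

We use two further facts from these sources. First, a $k$--homogeneous functor
on finite complexes has the form
$X\mapsto L_{T(t)}(W\wedge X^{\wedge k})_{h\Sigma_k}$. Second, the $k$th cross
effect $\crs_kP_kF$ is the multilinearization of $\crs_kF$.

\subsection{The tower of $\Phi_n$}\label{sec:phitower}
By \ref{sec:BK}(ii), the tower of $\Phi_n$ is obtained by applying $\Phi_n$ to
the tower of the identity. Hence $h$ is the map $\Phi_n\to P_1\Phi_n$, and by
\cite{AM} the layers are
$$D_j\Phi_n(X)=L_{T(n)}(K_j^\vee\wedge X^{\wedge j})_{h\Sigma_j}.$$
Here $K_j$ is the partition complex. It is the finite pointed
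$\Sigma_j$--complex with one $d$--cell for each strict chain of length $d$ from
the least to the greatest partition of $\{1,\dots,j\}$.

\begin{thm}[Arone--Mahowald]\label{thm:AM}
If $S$ is an odd sphere and $k\geq p^n$, then $\Phi_nS\to P_k\Phi_n(S)$ is an
equivalence.
\end{thm}

This is proved in \cite{AM}; see also \cite[Section 8]{K08}. It combines with
Tate vanishing to give a well-known finiteness property.

\begin{lem}\label{lem:dual}
If a finite group $G$ acts on a finite spectrum $M$, then $L_{T(n)}M_{hG}$ is
dualizable in $\Sp_{T(n)}$. Consequently $\Phi_nS^3$ is dualizable.
\end{lem}

\begin{proof}
Homotopy orbits and homotopy fixed points of $G$ agree in $\Sp_{T(n)}$ by
\cite{K04}. Hence the functor $\hom(M_{hG},-)=(M^\vee\otimes_n-)^{hG}$
preserves colimits, which gives the first claim. The second follows from
\ref{sec:phitower} and Theorem \ref{thm:AM}.
\end{proof}

\subsection{Spheres at height one}\label{sec:one}
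Let $B_m$ be the $2(p-1)m$--skeleton of the $p$--local space $B\Sigma_p$.
Mahowald \cite{Mah} and Thompson \cite{Tho} give equivalences
$$\Sigma^{-2m-1}\Phi_1S^{2m+1}\simeq L_{K(1)}\Sigma^\infty B_m$$
under which double suspension becomes the inclusion of skeleta. In $p$--local
$K$--theory we have $K_0B_m=0$ and $K_1B_m=\Z/p^m$, and the inclusions induce
injections. So the element of order $p$ gives a class in mod $p$ $K$--homology
which survives to the colimit over $m$. Since $\partial h$ is an equivalence,
we conclude:
\begin{enumerate}
\item[(i)] $K_0\Phi_1S^{2m+1}=\Z/p^m$ and $K_1\Phi_1S^{2m+1}=0$;
\item[(ii)] $h\colon\Phi_1S^r\to L_{T(1)}\Sigma^\infty S^r$ is onto in
$K(1)$--homology for every $r\geq3$.
\end{enumerate}

\section{Product-preserving functors have the tower of $\Phi_t$}

Fix $t\geq1$ and a reduced functor $F\colon\Scal_*\to\Sp_{T(t)}$. We compare
$F$ with a multiple of $\Phi_t$.

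\subsection{The comparison map}\label{sec:map}
The effect of $F$ on morphisms is a pointed map
$$\Map(A,X)\longrightarrow\Omega^\infty\hom(FA,FX).$$
The function spectrum is $T(t)$--local. Applying $\Phi_t$ therefore gives a map
$$c_A\colon\Phi_t\Map(A,X)\longrightarrow\hom(FA,FX),$$
natural in $A$ and $X$. For $A=S^m$ the source is $\Sigma^{-m}\Phi_tX$, so
$c_A$ is adjoint to a natural transformation
$$b_m\colon Q_mF\otimes_t\Phi_t\longrightarrow F.$$
Each reduced contravariant functor $G$ has a canonical map
$G(\Sigma A)\to\Omega G(A)$, and $c$ commutes with these maps. For the source
of $c$ the canonical map is an equivalence. For the target it is induced by
$\Sigma FA\to F(\Sigma A)$. Hence $b_{m+1}$ restricts to $b_m$, and we obtain
$$a\colon\partial F\otimes_t\Phi_t\longrightarrow F.$$
For a transformation $\theta\colon F\to F'$, the two evident maps
$\Map(A,X)\to\Omega^\infty\hom(FA,F'X)$ agree. Thus
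$\theta\, b_m\simeq b'_m\,(Q_m\theta\otimes1)$, where $b'_m$ is the map
belonging to $F'$.

\begin{thm}\label{thm:products}
If $F$ preserves finite products, then $a$ induces an equivalence
$$\partial F\otimes_tP_k\Phi_t(X)\simeq P_kF(X)$$
for every finite complex $X$ and every $k$.
\end{thm}

The proof is given in \ref{sec:prodproof}, after two lemmas.

\begin{lem}\label{lem:first}
For every reduced $F$, the map $\partial a$ is an equivalence.
\end{lem}

\begin{proof}
Let $F'=P_1F$. All maps of the sequence $Q_mF'$ are equivalences, so each term
is identified with $F'(S^0)=\partial F$. Under this identification $Q_m\eta$ is
the structure map $\iota_m\colon Q_mF\to\partial F$, and $b'_m\simeq b'_0$.

The map $X=\Map(S^0,X)\to\Omega^\infty\hom(F'S^0,F'X)$ extends to an infinite
loop map on $\Omega^\infty\Sigma^\infty X$. Therefore $b'_0$ is the composite
$$\partial F\otimes_t\Phi_tX\xrightarrow{\ 1\otimes h\ }
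\partial F\otimes_t\Sigma^\infty X\longrightarrow F'X,$$
where the second map is the assembly. The assembly is an equivalence for finite
$X$, since both of its sides are reduced and excisive and it is an equivalence
for $S^0$. On finite complexes we thus have $\eta\,b_m\simeq\iota_m\otimes h$.

It follows that the maps $\partial\eta\circ\partial a$ and
$1\otimes\partial h$ out of $\partial F\otimes_t\partial\Phi_t$ agree on each
$Q_mF\otimes_t\partial\Phi_t$. So they induce the same map on $\pi_*(V\wedge-)$
for $V$ of type $t$. Since $\partial\eta$ and $\partial h$ are equivalences, so
is $\partial a$.
\end{proof}

\begin{lem}\label{lem:zero}
Suppose $C\colon\Scal_*\to\Sp_{T(t)}$ preserves finite products and
$\partial C=0$. Then $P_kC$ vanishes on finite complexes for every $k$.
\end{lem}

\begin{proof}
We restrict to finite complexes and use induction, starting from $P_1C=0$. Let
$k\geq2$ and assume $P_{k-1}C=0$. Then $H=P_kC$ is homogeneous, say
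$H(X)=L_{T(t)}(W\wedge X^{\wedge k})_{h\Sigma_k}$.

For a functor $G$, the cross effect $\crs_kG(X_1,\dots,X_k)$ is the total fiber
of the cube $I\mapsto G(\bigvee_{i\in I}X_i)$. Here $I$ runs over the subsets
of $\{1,\dots,k\}$, and the maps are projections. Define $\crs^\times_kG$ in
the same way with products in place of wedges. There is a natural map
$\crs_kG\to\crs_k^\times G$.

Since $C$ preserves products and $k\geq2$, we have $\crs_k^\times C=0$. On the
other hand, the composite map of cubes
$$\Sigma^\infty\bigvee_{i\in I}X_i\longrightarrow
\Sigma^\infty\prod_{i\in I}X_i\longrightarrow\prod_{i\in I}\Sigma^\infty X_i$$
is an equivalence, and $H$ factors through $\Sigma^\infty$. So
$\crs_kH\to\crs_k^\times H$ has a natural left inverse. Hence the
transformation $\crs_kC\to\crs_kH$ factors through $\crs_k^\times C$ and is
null. By \ref{sec:towers} it also exhibits $\crs_kH$ as the multilinearization
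of $\crs_kC$. Thus $\crs_kH=0$, and $L_{T(t)}W=\crs_kH(S^0,\dots,S^0)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:products}}\label{sec:prodproof}
The source and target of $a$ preserve finite products, and so does its cofiber
$C$. We have $\partial C=0$ by Lemma \ref{lem:first}. The theorem now follows
from Lemma \ref{lem:zero} and the exactness of $P_k$.\qed

\section{The transchromatic formula}

We now apply Theorem \ref{thm:products} to functors which factor through a
higher height.

\subsection{Spherically resolved spaces}\label{sec:resolved}
The \emph{spherically resolved} spaces form the smallest class such that:
\begin{enumerate}
\item[(i)] it contains the odd spheres and the spaces with only finitely many
nonzero homotopy groups;
\item[(ii)] it is closed under retracts;
\item[(iii)] if it contains two terms of a fiber sequence, then it contains the
third.
\end{enumerate}
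By the path fibration, $X$ is in the class if and only if $\Omega X$ is. The
James fibrations $S^{2m-1}\to\Omega S^{2m}\to\Omega S^{4m-1}$ show that the
even spheres are in it. It therefore contains the classical compact groups,
together with their Stiefel, Grassmann and flag manifolds.

\begin{thm}\label{thm:formula}
Let $1\leq t\leq n$, let $\Lambda\colon\Sp_{T(n)}\to\Sp_{T(t)}$ be any exact
functor, and put $Q_\Lambda=\partial(\Lambda\Phi_n)$. Then the natural map
$$a\colon Q_\Lambda\otimes_t\Phi_tX\longrightarrow\Lambda\Phi_nX$$
has the following properties:
\begin{enumerate}
\item[\rm(i)] it is an equivalence when $X$ is spherically resolved;
\item[\rm(ii)] when $X$ is a finite complex, each map
$1\otimes\eta\colon Q_\Lambda\otimes_t\Phi_tX\to
Q_\Lambda\otimes_tP_k\Phi_t(X)$ factors through $a$.
\end{enumerate}
\end{thm}

\begin{proof}
The functor $F=\Lambda\Phi_n$ preserves finite limits. For finite $X$, consider
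the commutative square
$$\begin{array}{ccc}
Q_\Lambda\otimes_t\Phi_tX&\xrightarrow{\quad a\quad}&F(X)\\
\big\downarrow{\scriptstyle 1\otimes\eta}&&\big\downarrow{\scriptstyle\eta}\\
Q_\Lambda\otimes_tP_k\Phi_t(X)&\xrightarrow{\ \ P_ka\ \ }&P_kF(X).
\end{array}$$
The lower map is an equivalence by Theorem \ref{thm:products}. This gives (ii).

Now let $X$ be an odd sphere and let $k=p^n$. Since $k\geq p^t$, the left map
is an equivalence by Theorem \ref{thm:AM} at height $t$. So the right map has a
right inverse. Since $\Lambda$ is exact, the functor $\Lambda P_k\Phi_n$ is
$k$--excisive. Hence the map $F\to\Lambda P_k\Phi_n$ factors as
$$F\xrightarrow{\ \eta\ }P_kF\longrightarrow\Lambda P_k\Phi_n.$$
This composite is an equivalence at $X$ by Theorem \ref{thm:AM} at height $n$.
So the right map of the square also has a left inverse. It is therefore an
equivalence, and so is $a$.

Finally, both sides of $a$ preserve fiber sequences and retracts, and both
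vanish on spaces with only finitely many nonzero homotopy groups. This gives
(i).
\end{proof}

Some restriction on $X$ is necessary in both parts. For example, $\Phi_nSU=0$
for $n\geq2$, whereas $h$ is a split injection on the nonzero spectrum
$\Phi_1SU$.

\section{The coefficient spectrum for Morava $E$--theory}

To use Theorem \ref{thm:formula} we must know that $Q_\Lambda$ can be nonzero.
We continue to assume $1\leq t\leq n$.

\subsection{The residue field at height $t$}\label{sec:kappa}
Let $E$ be a Lubin--Tate spectrum of height $n$ over an algebraically closed
field $L$ of characteristic $p$. Thus $E_0=W(L)[[u_1,\dots,u_{n-1}]]$. If
$M\in\Sp_{T(n)}$ is dualizable, then $E\otimes_nM$ is a perfect $E$--module.
Indeed, it is $K(n)$--local with finite dimensional reduction modulo the
maximal ideal, so its homotopy is finitely generated over the regular ring
$E_*$ (compare \cite[Section 8]{HSt}).

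Let $\pp=(p,u_1,\dots,u_{t-1})$. Let $\kappa$ be the $E$--ring spectrum
obtained by killing this regular sequence and inverting $E_0-\pp$ \cite{Str}.
Its homotopy is a $2$--periodic graded field with $\kappa_0$ the fraction field
of $E_0/\pp$. By \cite[Proposition 1.8]{HS}, the spectrum $\kappa$ is a wedge
of suspensions of $K(t)$, and hence so is every $\kappa$--module. We obtain an
exact functor
$$\Lambda_\kappa\colon\Sp_{T(n)}\longrightarrow\Sp_{T(t)},\qquad
\Lambda_\kappa M=\kappa\wedge_E(E\otimes_nM).$$
For a reduced functor $G\colon\Scal_*\to\Sp_{T(n)}$, the spectrum
$\partial(\Lambda_\kappa G)$ is an ordinary colimit of $\kappa$--modules. If
its homotopy groups are finite dimensional over $\kappa_0$, we write
$$\chi(G)=\dim\pi_0\partial(\Lambda_\kappa G)-
\dim\pi_1\partial(\Lambda_\kappa G).$$
Finite dimensionality passes to extensions, and $\chi$ is additive on cofiber
sequences of functors.

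\begin{thm}\label{thm:euler}
The $\kappa$--module $Q_\kappa=\partial(\Lambda_\kappa\Phi_n)$ has finite
dimensional homotopy groups, and
$$\chi(\Phi_n)=\prod_{i=t}^{n-1}(1-p^i).$$
In particular $Q_\kappa\neq0$.
\end{thm}

We prove this in \ref{sec:eulerproof}. It gives a counterpart, for periodic
homotopy, of Bousfield's theorem that $K(n)$--equivalences of spaces are
$K(t)$--equivalences \cite{B99a}.

\begin{cor}\label{cor:descent}
For spherically resolved $X$ there is a natural equivalence
$$\kappa\wedge_E(E\otimes_n\Phi_nX)\simeq Q_\kappa\wedge\Phi_tX .$$
If a map of spherically resolved spaces induces an isomorphism on
$K(n)_*\Phi_n$, then it induces one on $K(t)_*\Phi_t$. Moreover
$\Lambda_\kappa\Phi_nS^3\neq0$ whenever $1\leq t\leq n$.
\end{cor}

\begin{proof}
The equivalence is Theorem \ref{thm:formula}(i). Since $Q_\kappa$ is a nonempty
wedge of suspensions of $K(t)$, it shows that $K(n)_*\Phi_nX=0$ implies
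$K(t)_*\Phi_tX=0$. We apply this to the fiber of a map for the second claim. We
also apply it to $S^3$ with the pair of heights $(t,1)$. By \ref{sec:one}, this
gives $K(t)_*\Phi_tS^3\neq0$, and the last claim follows from the equivalence.
\end{proof}

\subsection{Characters at height $t$}\label{sec:char}
Let $\Ocal$ be the completion of the local ring $(E_0)_\pp$. It is a complete
regular local ring with residue field $\kappa_0$. Let $\mathbb F$ be an
algebraic closure of its fraction field. The integral closure of $\Ocal$ in
$\mathbb F$ is a local ring, and ``unit'' will refer to this ring.

The $p^i$--torsion points of the formal group of $E$ are the roots in
$\mathbb F$ of the Weierstrass polynomial of $[p^i](x)$. We identify the group
of all torsion points with the character group $(\Q_p/\Z_p)^n$ of $\Z_p^n$, and
we write $x(\lambda)$ for the coordinate of a character $\lambda$. The
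$p^i$--torsion points for which $x(\lambda)$ is not a unit are the points of
the identity component of the $p^i$--torsion group scheme over $\Ocal$. They
form a subgroup of order $p^{it}$, since the formal group has height $t$ at
$\pp$. The union of these subgroups is thus isomorphic to $(\Q_p/\Z_p)^t$. Its
annihilator $\Gamma\subset\Z_p^n$ is a direct summand of rank $n-t$, and
$$x(\lambda)\text{ is a unit}\quad\Longleftrightarrow\quad
\lambda\text{ is nontrivial on }\Gamma.$$

Call a homomorphism $\alpha\colon\Z_p^n\to\Sigma_j$ \emph{admissible} if
$\alpha(\Gamma)$ acts transitively on $\{1,\dots,j\}$. For a subgroup
$H\subset\Sigma_j$, put $G_H(X)=L_{T(n)}\Sigma^\infty(X^{\wedge j})_{hH}$.

\begin{lem}\label{lem:count}
The homotopy groups of $\partial(\Lambda_\kappa G_H)$ are finite dimensional,
and $\chi(G_H)$ is the number of $H$--conjugacy classes of admissible
homomorphisms $\Z_p^n\to H$.
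\end{lem}

\begin{proof}
Let $U=\C^j/\C$ be the reduced permutation representation, with Euler class
$e\in E^0(BH_+)$. Then $Q_{2r}G_H$ is the localized Thom spectrum of $rU$ over
$BH$. The map to $Q_{2r+2}G_H$ comes from the diagonal
$S^2\to(S^2)^{\wedge j}$, so it is induced by $S^0\subset S^U$. By Lemma
\ref{lem:dual} the modules $E\otimes_nQ_{2r}G_H$ are perfect. By the Thom
isomorphism, their duals form the tower in which each term is
$\hom(\Sigma^\infty BH_+,E)$ and each map is multiplication by $e$. Hence
$\pi_*\partial(\Lambda_\kappa G_H)$ is dual to
$$\pi_*\bigl(\kappa\wedge_E\hom(\Sigma^\infty BH_+,E)\bigr)[e^{-1}],$$
which is finite dimensional in each degree.

Let $M=\Ocal\otimes_{E_0}E^*(BH_+)$, regarded as a finitely generated
$\Z/2$--graded $\Ocal$--module. Since $\Ocal$ is complete, the finite algebra
$\Ocal[e]$ acting on $M$ is a product of local rings. So $M=M'\oplus M''$,
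where $e$ is a unit in the factors acting on $M'$ and is nilpotent modulo $\pp$
in those acting on $M''$. After inverting $e$, the K\"unneth spectral sequence
for the displayed groups starts from $\Tor^\Ocal_*(\kappa_0,M')$. Over a
regular local ring, the alternating sum of the dimensions of these Tor groups
is the rank. Thus $\chi(G_H)$ is the even rank of $M'$ minus its odd rank.

By \cite[Theorem C]{HKR}, the algebra $\mathbb F\otimes_\Ocal M$ is even and
consists of the $\mathbb F$--valued functions on conjugacy classes of
homomorphisms $\alpha\colon\Z_p^n\to H$. The value of $e$ at $\alpha$ is the
product of the $x(\lambda)$ over the characters $\lambda$ in a decomposition of
$\alpha^*U$. The eigenvalues of $e$ on $M'$ are units, and those on $M''$ are
not. So the rank of $M'$ is the number of classes $\alpha$ at which this
product is a unit. By \ref{sec:char}, the product is a unit exactly when
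$U^{\alpha(\Gamma)}=0$, that is, when $\alpha$ is admissible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:euler}}\label{sec:eulerproof}
The colimit defining $Q_\kappa$ can be taken over odd spheres. By Theorem
\ref{thm:AM} we may therefore replace $\Phi_n$ by $P_{p^n}\Phi_n$. By
\ref{sec:phitower}, the latter has a finite filtration with one quotient
$\Sigma^{-d}G_H$ for each equivariant cell $(\Sigma_j/H)_+\wedge S^d$ of each
$K_j$ with $j\leq p^n$. Finite dimensionality now follows from Lemma
\ref{lem:count}.

The image $A$ of an admissible $\alpha$ is a transitive abelian subgroup of
$\Sigma_j$. It is thus simply transitive and is its own centralizer. The
classes counted in Lemma \ref{lem:count} correspond to the $\Sigma_j$--orbits
of pairs consisting of an admissible $\alpha$ and a point of $(\Sigma_j/H)^A$.
The centralizer $A$ acts trivially on this fixed set. Summing over cells, we
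find
$$\chi(D_j\Phi_n)=\sum_{[\alpha]}\tilde\chi(K_j^A),$$
where $[\alpha]$ runs over the $\Sigma_j$--conjugacy classes of admissible
homomorphisms and $\tilde\chi$ is the reduced Euler characteristic.

The $A$--invariant partitions correspond to the subgroups of $A$. So
$\tilde\chi(K_j^A)$ is the M\"obius number of the subgroup lattice of $A$. By
\cite{Hal}, this is $(-1)^rp^{r(r-1)/2}$ when $A\cong(\Z/p)^r$, and it is zero
for all other $p$--groups.

Taking kernels identifies the classes $[\alpha]$ with the subgroups
$\Delta\subset\Z_p^n$ of index $j$ such that $\Delta+\Gamma=\Z_p^n$. To specify
such a subgroup with quotient $(\Z/p)^r$, we choose a quotient of $\Gamma$ of
this form and then extend the quotient map over a complement $\Z_p^t$ of
$\Gamma$. There are $\binom{n-t}{r}_p\,p^{tr}$ choices, where the first factor
is a Gaussian binomial coefficient. All of them have $j=p^r\leq p^n$. The
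Gaussian binomial theorem now gives
$$\chi(\Phi_n)=\sum_{r=0}^{n-t}(-1)^rp^{r(r-1)/2}\binom{n-t}{r}_pp^{tr}
=\prod_{i=t}^{n-1}(1-p^i).$$
This completes the proof.\qed

\section{Bousfield classes of periodic homotopy}

We next exploit the freedom to choose $\Lambda$ in Theorem \ref{thm:formula}.

\begin{defn}\label{defn:visible}
A space $X$ is \emph{visible at height $t$} if one of the following holds:
\begin{enumerate}
\item[(i)] $X$ is spherically resolved and $K(t)_*\Phi_tX\neq0$;
\item[(ii)] $X$ is a finite complex, and for some $k$ the map
$\Phi_tX\to P_k\Phi_t(X)$ is nonzero in $K(t)$--homology.
\end{enumerate}
A space $X$ is \emph{full at height $n$} if $Y\otimes_n\Phi_nX\neq0$ for every
nonzero $Y\in\Sp_{T(n)}$.
\end{defn}

Equivalently, $X$ is full at height $n$ when the spectra $\Phi_vX$ of
\ref{sec:BK}(i) have the same Bousfield class as $T(n)$. Taking $Y=K(n)$, we
see that a full space has $K(n)_*\Phi_nX\neq0$.

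\begin{thm}\label{thm:full}
A space which is visible at height $t$ is full at every height $n\geq t$.
\end{thm}

The proof, in \ref{sec:fullproof}, rests on the following choice of functor.

\begin{lem}\label{lem:choice}
Let $1\leq t\leq n$, and let $Y\in\Sp_{T(n)}$ be nonzero. There is an exact
functor $\Lambda\colon\Sp_{T(n)}\to\Sp_{T(t)}$ such that
$K(t)_*Q_\Lambda\neq0$ and such that $\Lambda M=0$ whenever $Y\otimes_nM=0$.
\end{lem}

\begin{proof}
Let $L_Y$ be Bousfield localization at $Y\wedge V$, where $V$ is finite of type
$n$. Its local objects are $T(n)$--local, and its acyclic objects are the $M$
with $Y\otimes_nM=0$. Thus $R=L_YS^0$ is a nonzero $T(n)$--local
$E_\infty$--ring. If $N\in\Sp_{T(n)}$ is dualizable, then
$R\otimes_nN=\hom(N^\vee,R)$ is local, and hence $L_YN\simeq R\otimes_nN$.

Let $D=\Phi_nS^3$, which is dualizable by Lemma \ref{lem:dual}, and define
$$\Lambda M=L_{K(t)}L_Y(D^\vee\otimes_nM).$$
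This functor is exact, and it vanishes on $M$ when $Y\otimes_nM=0$. Theorem
\ref{thm:formula}(i) gives
$$Q_\Lambda\otimes_t\Phi_tS^3\simeq\Lambda D\simeq
L_{K(t)}(R\otimes_nD^\vee\otimes_nD).$$
So it suffices to show that the ring spectrum $R\otimes_nD^\vee\otimes_nD$ has
nonzero $K(t)$--homology.

The chromatic Nullstellensatz \cite{BSY} states that every nonzero
$T(n)$--local $E_\infty$--ring has an $E_\infty$--map to a Lubin--Tate spectrum
of height $n$ over an algebraically closed field. Choose such a map $R\to E$.
Let $\kappa$ be as in \ref{sec:kappa}, and let $N$ be the perfect $E$--module
$E\otimes_nD$. We obtain a map of ring spectra
$$R\otimes_nD^\vee\otimes_nD\longrightarrow N^\vee\wedge_EN.$$
By Corollary \ref{cor:descent} we have $\kappa\wedge_EN\neq0$. Since $N$ is a
retract of $N^\vee\wedge_EN\wedge_EN$, it follows that
$\kappa\wedge_EN^\vee\wedge_EN\neq0$. The bar construction for $\wedge_E$ then
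shows that $\kappa\wedge(N^\vee\wedge_EN)\neq0$. So the target of our ring map
has nonzero $K(t)$--homology, and hence so does its source.
\end{proof}

\subsection{Proof of Theorem \ref{thm:full}}\label{sec:fullproof}
Suppose that $Y\otimes_n\Phi_nX=0$ for some nonzero $Y\in\Sp_{T(n)}$, and take
$\Lambda$ as in Lemma \ref{lem:choice}. Then $\Lambda\Phi_nX=0$. In case (i) of
Definition \ref{defn:visible}, Theorem \ref{thm:formula}(i) gives
$Q_\Lambda\otimes_t\Phi_tX=0$. In case (ii), Theorem \ref{thm:formula}(ii)
shows that $Q_\Lambda\otimes_t\Phi_tX\to Q_\Lambda\otimes_tP_k\Phi_t(X)$ is
null. Since $K(t)_*Q_\Lambda\neq0$, either conclusion contradicts the K\"unneth
theorem.\qed

\section{Examples of full spaces}

By Theorem \ref{thm:full}, one calculation at height one establishes fullness
at all heights. We call a space an \emph{iterated sphere bundle} if it lies in
the smallest class which contains the spheres of dimension at least $2$, and
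which contains the total space of a fibration whenever it contains the fiber
and the base. Examples are $SU(N)$ for $N\geq2$, $Sp(N)$ for $N\geq1$,
$Spin(N)$ for $N\geq3$, and $G_2$.

\begin{thm}\label{thm:examples}
Each of the following spaces $X$ is full at every height $n\geq1$:
\begin{enumerate}
\item[\rm(i)] a finite complex admitting a map $S^m\to X$, with $m\geq3$, which
is nonzero in $K(1)$--homology;
\item[\rm(ii)] a simply connected finite complex with $H_*(X;\Z_{(p)})$ nonzero
and torsion-free, and with $H_2(X;\Z_{(p)})=0$;
\item[\rm(iii)] an iterated sphere bundle;
\item[\rm(iv)] a nontrivial simply connected compact Lie group, when $p$ is
odd;
\item[\rm(v)] a simply connected finite complex with $H_*(X;\Q)\neq0$, when $p$
lies outside a finite set of primes depending on $X$.
\end{enumerate}
Moreover, for each $t\geq1$ there is an $r$ with the following property. If $W$
is a finite complex with $K(t)_*W\neq0$, then $\Sigma^rW$ is full at every
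height $n\geq t$. For $t=1$ we may take $r=3$.
\end{thm}

\begin{proof}
In cases (i)--(iv) we show that $X$ is visible at height one.

In (i), the map $h\colon\Phi_1X\to L_{T(1)}\Sigma^\infty X=P_1\Phi_1(X)$ is
nonzero in $K(1)$--homology, by \ref{sec:one}(ii) and naturality.

In (ii), the Hurewicz theorem gives a map $S^m\to X$, with $m\geq3$, which is
nonzero in mod $p$ homology. The Atiyah--Hirzebruch spectral sequence for
$K(1)_*X$ collapses because the homology is torsion-free. So (i) applies.

In (iii), let $\ell(X)$ be the length of $K_0\Phi_1X$ minus that of
$K_1\Phi_1X$. By \ref{sec:one}(i) we have $\ell(S^{2m+1})=m$. The James
fibration gives $\ell(S^{2m})=(2m-1)-(m-1)=m$. Since $\ell$ is additive in
fibrations, it is defined and positive on every iterated sphere bundle. Thus
$K_*\Phi_1X$ consists of finite $p$--groups, not all zero, and
$K(1)_*\Phi_1X\neq0$. Also $X$ is spherically resolved.

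In (iv), let $M=PK^1(X;\Z_p)$ be the module of primitives, with its
topologically nilpotent operation $\theta=\psi^p/p$. Bousfield
\cite[Section 8]{B99} shows that $h^*$ induces an isomorphism
$M/\theta M\cong K^1(\Phi_1X;\Z_p)$. This is a nonzero finite $p$--group. So
$h$ is nonzero in mod $p$ $K$--cohomology, and hence in $K(1)$--homology.

For (v), let $X'\to X$ be the principal torus bundle which kills the
torsion-free quotient of $\pi_2X$. Then $X'$ is a simply connected finite
complex with $H_2(X';\Q)=0$, and $\Phi_nX'\simeq\Phi_nX$. If $X'$ were
rationally trivial, then $X$ would be rationally equivalent to the classifying
space of a torus. This is impossible, since $X$ is finite and rationally
nontrivial. So (ii) applies to $X'$ whenever $H_*(X';\Z)$ has no $p$--torsion.

For the last claim, recall that $\partial h$ is an equivalence. Hence there is
an $r$ for which $h\colon\Phi_tS^r\to L_{T(t)}\Sigma^\infty S^r$ is onto in
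$K(t)$--homology, and $r=3$ works for $t=1$ by \ref{sec:one}(ii). The assembly
map $\Phi_tS^r\otimes_t\Sigma^\infty W\to\Phi_t\Sigma^rW$, followed by $h$, is
$h\otimes1$. So $h$ is onto in $K(t)$--homology for $\Sigma^rW$, and this
complex is visible at height $t$.
\end{proof}

\section{Completions above height one}

We finally compare full spaces with their localizations and completions.

\subsection{The Bendersky--Thompson completions}\label{sec:BT}
Let $A$ be a ring spectrum which is $E(n)_*$--local, such as $E(n)$, $K(n)$,
$v_n^{-1}BP$, or a Lubin--Tate spectrum of height $n$. By
\cite[4.9, 5.7 and 7.8]{B03}, the completion $\hat X_A$ is the total space of a
fibrant cosimplicial space whose terms are retracts of spaces $\Omega^\infty N$
for $A$--module spectra $N$. Such an $N$ is a retract of $A\wedge N$, and is
$E(n)_*$--local by the smash product theorem \cite[7.5.6]{Rav}. Hence
$\hat X_A$ is an $E(n)_*$--local space. The associated homotopy spectral
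sequence with coefficients in $V$ abuts to $\pi_*(\hat X_A;V)$.

\begin{thm}\label{thm:failure}
Let $n\geq2$, and let $X$ be full at height $n$. Then $\Phi_nX$ is not
$K(n)$--local, and no map from $X$ to an $E(n)_*$--local space is a
$v_n$--periodic equivalence. This applies to the $E(n)_*$--localization of $X$
and to the completions of \ref{sec:BT}. Thus, for every $A$ as in \ref{sec:BT}
and every $V$ and $v$ as in \ref{sec:BK}{\rm(i)}, the map
$$v^{-1}\pi_*(X;V)\longrightarrow v^{-1}\pi_*(\hat X_A;V)$$
is not an isomorphism.
\end{thm}

In particular, these conclusions hold at every height $n\geq2$ for each space
in Theorem \ref{thm:examples}(i)--(v). For the proof we need the following
consequence of Bousfield's work \cite{B01}.

\begin{lem}\label{lem:local}
If $Z$ is an $E(n)_*$--local space, then $\Phi_nZ$ is $K(n)$--local.
\end{lem}

\begin{proof}
Take $V$ and $v$ as in \ref{sec:BK}(i). Since $v$ is an $E(n)_*$--equivalence,
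the map $v^*\colon\Map(V,Z)\to\Omega^d\Map(V,Z)$ is an equivalence. So
$\Omega^\infty\Phi_vZ\simeq\Map(V,Z)$.

Let $Y$ be a $K(n)$--acyclic spectrum. Every spectrum is $T(n)$--equivalent to
a suspension spectrum (\cite{B01}; see \cite[Section 6]{K08}), so we may choose
a space $W$ with $L_{T(n)}\Sigma^\infty W\simeq L_{T(n)}Y$. Then $W\wedge V$ is
$K(i)$--acyclic for $0\leq i\leq n$, and hence is $E(n)_*$--acyclic. Therefore
$$\Omega^\infty\hom(Y,\Phi_vZ)\simeq\Map(W\wedge V,Z)\simeq *.$$
The same holds for every shift of $Y$, so $V^\vee\wedge\hom(Y,\Phi_nZ)=0$.
Since $\hom(Y,\Phi_nZ)$ is $T(n)$--local, it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:failure}}
For $n\geq2$ and every prime, there is a nonzero $T(n)$--local spectrum $Y$
with $K(n)_*Y=0$ by \cite{BHLS}. Suppose that $\Phi_nX$ were $K(n)$--local, and
let $V$ be finite of type $n$. Then $V\wedge Y\wedge\Phi_nX$ would be
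$E(n)_*$--local by the smash product theorem. It is also $E(n)_*$--acyclic, so
it would vanish. This gives $Y\otimes_n\Phi_nX=0$, which contradicts fullness.
The remaining claims follow from Lemma \ref{lem:local} and \ref{sec:BT}.\qed

\begin{thebibliography}{99}

\bibitem{AM} G Arone, M Mahowald, \emph{The Goodwillie tower of the identity
functor and the unstable periodic homotopy of spheres}, Invent. Math. 135
(1999).

\bibitem{BHS} S Barkan, G Heuts, Y Shi, \emph{On periodic homotopy and homology
equivalences of spaces}, arXiv:2604.10867.

\bibitem{BR} M Behrens, C Rezk, \emph{The Bousfield--Kuhn functor and
topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020).

\bibitem{BD} M Bendersky, D\,M Davis, \emph{$v_1$--periodic homotopy groups of
$SO(n)$}, Mem. Amer. Math. Soc. 172 (2004).

\bibitem{BT} M Bendersky, R\,D Thompson, \emph{The Bousfield--Kan spectral
sequence for periodic homology theories}, Amer. J. Math. 122 (2000).

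\bibitem{B99} A\,K Bousfield, \emph{The $K$--theory localizations and
$v_1$--periodic homotopy groups of $H$--spaces}, Topology 38 (1999).

\bibitem{B99a} A\,K Bousfield, \emph{On $K(n)$--equivalences of spaces},
Contemp. Math. 239 (1999).

\bibitem{B01} A\,K Bousfield, \emph{On the telescopic homotopy theory of
spaces}, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{B03} A\,K Bousfield, \emph{Cosimplicial resolutions and homotopy
spectral sequences in model categories}, Geom. Topol. 7 (2003) 1001--1053.

\bibitem{BH} L Brantner, G Heuts, \emph{The $v_n$--periodic Goodwillie tower on
wedges and cofibres}, Homology Homotopy Appl. 22 (2020).

\bibitem{BHLS} R Burklund, J Hahn, I Levy, T\,M Schlank, \emph{$K$--theoretic
counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem{BSY} R Burklund, T\,M Schlank, A Yuan, \emph{The chromatic
Nullstellensatz}, arXiv:2207.09929.

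\bibitem{Goo} T\,G Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol.
7 (2003).

\bibitem{Hal} P Hall, \emph{The Eulerian functions of a group}, Quart. J. Math.
7 (1936).

\bibitem{Heu} G Heuts, \emph{Lie algebras and $v_n$--periodic spaces}, Ann. of
Math. 193 (2021).

\bibitem{HKR} M\,J Hopkins, N\,J Kuhn, D\,C Ravenel, \emph{Generalized group
characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13
(2000).

\bibitem{HS} M\,J Hopkins, J\,H Smith, \emph{Nilpotence and stable homotopy
theory II}, Ann. of Math. 148 (1998).

\bibitem{HSt} M Hovey, N\,P Strickland, \emph{Morava $K$--theories and
localisation}, Mem. Amer. Math. Soc. 139 (1999).

\bibitem{K04} N\,J Kuhn, \emph{Tate cohomology and periodic localization of
polynomial functors}, Invent. Math. 157 (2004).

\bibitem{K08} N\,J Kuhn, \emph{A guide to telescopic functors}, Homology
Homotopy Appl. 10 (2008).

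\bibitem{Lur} J Lurie, \emph{Higher algebra} (2017).

\bibitem{Mah} M Mahowald, \emph{The image of $J$ in the $EHP$ sequence}, Ann.
of Math. 116 (1982).

\bibitem{MT} M Mahowald, R\,D Thompson, \emph{The $K$--theory localization of
an unstable sphere}, Topology 31 (1992).

\bibitem{Rav} D\,C Ravenel, \emph{Nilpotence and periodicity in stable homotopy
theory}, Ann. of Math. Studies 128 (1992).

\bibitem{Shi} Y Shi, \emph{Universal property of the Bousfield--Kuhn functor},
arXiv:2410.01116.

\bibitem{Sta} N Stapleton, \emph{Transchromatic generalized character maps},
Algebr. Geom. Topol. 13 (2013).

\bibitem{Str} N\,P Strickland, \emph{Products on $MU$--modules}, Trans. Amer.
Math. Soc. 351 (1999).

\bibitem{Tho} R\,D Thompson, \emph{The $v_1$--periodic homotopy groups of an
unstable sphere at odd primes}, Trans. Amer. Math. Soc. 319 (1990).

\bibitem{Zhu} Y Zhu, \emph{Morava $E$--homology of Bousfield--Kuhn functors on
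odd-dimensional spheres}, Proc. Amer. Math. Soc. 146 (2018).

\end{thebibliography}
\end{document}
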